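\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\p}{\partial}
\newcommand{\pa}{\partial_{\vec\alpha}}
\newcommand{\ee}{\mathbf e}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cS}{\mathcal S}
\newcommand{\cZ}{\mathcal Z}
\begin{document}

\title[Global existence and the Rendall instability]{Global Existence and the Rendall Instability for Near-FLRW Solutions to the Euler-Einstein System with a Positive Cosmological Constant}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the future of small perturbations of the FLRW solutions on $\T^3$ to the Euler-Einstein system with a positive cosmological constant and equation of state $p=K\rho$, $1/3<K<2/3$. We assume neither symmetry nor irrotationality. Although the fluid moves far from the FLRW state, no shocks form, the spacetime is future causally geodesically complete, and its curvature tends to that of de Sitter space. For an open and dense set of perturbations, the fluid velocity becomes null away from a finite, possibly empty, set of points at infinity. At each of these points the density forms a spike with an explicit profile, and the density contrast blows up at an exact rate. This proves, in the above range, the instability predicted by Rendall in 2004. It was previously established only for plane-symmetric fluids on a fixed background with $K<4/9$. Spikes occur for an open set of arbitrarily small perturbations and are absent for another. Our description of the asymptotics fails for every $K\geq 2/3$.
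\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The Euler-Einstein system for a Lorentzian metric $\tilde g$, an energy density $\rho>0$ and a future-directed unit timelike vectorfield $\tilde u$, with a linear equation of state $p=K\rho$, is
\begin{equation}\label{E:EE}
\begin{gathered}
\widetilde{\mathrm{Ric}}_{\mu\nu}-\tfrac12\tilde R\tilde g_{\mu\nu}+\Lambda\tilde g_{\mu\nu}=T_{\mu\nu},\qquad \tilde\nabla^\mu T_{\mu\nu}=0,\\
T_{\mu\nu}=(1+K)\rho\,\tilde u_\mu\tilde u_\nu+K\rho\,\tilde g_{\mu\nu}.
\end{gathered}
\end{equation}
Here $\Lambda=3H^2>0$, and $K$ is the square of the speed of sound. The Friedmann-Lema\^{\i}tre-Robertson-Walker (FLRW) solutions with spatial slices $\T^3=(\R/2\pi\mathbb Z)^3$ are
\begin{equation}\label{E:FLRW}
\tilde g=-dt^2+a^2(t)\sum_{i=1}^3(dx^i)^2,\quad \tilde u=\p_t,\quad \rho=\bar\rho\,a^{-3(1+K)},\quad \frac{\dot a}{a}=\sqrt{H^2+\frac\rho3},
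\end{equation}
where $\bar\rho>0$ is a constant.

These solutions are future-stable when $0\le K\le1/3$ \cite{RS,S,LV,HS}. The dust case $K=0$, due to Had\v zi\'c and Speck \cite{HS}, completed this range. As they recall, the formal expansions of Rendall \cite{Re} point to something different for $K>1/3$. Rendall found that the fluid should approach the speed of light where the leading coefficient of its spatial velocity is non-zero. His expansions break down at the zeros of that coefficient, and he conjectured that the \emph{density contrast} $\p_x\rho/\rho$ blows up there as $t\to\infty$. This is now called the \emph{Rendall instability}. It has not been known, for any $K\in(1/3,1)$, whether general small perturbations of \eqref{E:FLRW} even exist globally.

\textbf{We prove global existence and Rendall's conjecture for the coupled system \eqref{E:EE}, without symmetry, when $1/3<K<2/3$.} The precise statement is Theorem~\ref{T:main}.

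\begin{theorem}[\textbf{Informal statement of the main result}]
Let $\Lambda>0$ and $1/3<K<2/3$.
\begin{enumerate}
\item Every sufficiently small smooth perturbation of the FLRW data has a future causally geodesically complete development, whose curvature tends to that of de Sitter space.
\item The late-time behavior of the fluid is governed by a $C^1$ one-form $V_\infty$ on $\T^3$. For an open and dense set of perturbations, its zeros are non-degenerate, and hence finite in number.
\item Away from the zeros, the fluid velocity becomes null and the density contrast stays bounded. At a non-degenerate zero, the density forms a spike of coordinate width $e^{-(3K-1)Ht}$ with an explicit profile, and the density contrast blows up at the exact rate $e^{(3K-1)Ht}$.
\item Arbitrarily close to the FLRW data there are open sets of data with spikes, and open sets of data without them.
\end{enumerate}
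\end{theorem}

\begin{remark}[\textbf{The spikes have an invariant meaning}]
The zeros of $V_\infty$ correspond bijectively to the flow lines of $\tilde u$ with infinite future length. Generically, then, all but finitely many fluid particles reach infinity in finite proper time. For the finiteness of proper time in tilted homogeneous models, see \cite{CHL}.
\end{remark}

\begin{remark}[\textbf{The instability is not generic}]
It has been expected that generic perturbations develop the Rendall instability \cite{M}. By item (4), this is not so. The perturbations without spikes that we construct are rotational.
\end{remark}

\begin{remark}[\textbf{The range $K\ge2/3$}]
In Sect.~\ref{S:threshold}, we show that the conclusions of Theorem~\ref{T:main} cannot all hold when $2/3\le K<1$. We do not decide whether singularities form in that range. For plane-symmetric fluids on de Sitter space, we prove that they do not.
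\end{remark}

\subsection{The initial value problem}
A \emph{data set} consists of a Riemannian metric $\mathring g$, a second fundamental form $\mathring\kappa$, a positive density and a spatial velocity on $\T^3$. We require them to be smooth and to satisfy the constraints
\begin{equation}\label{E:constraints}
\mathring R-|\mathring\kappa|^2+(\operatorname{tr}\mathring\kappa)^2-2\Lambda=2T(\hat N,\hat N),\qquad
(\operatorname{div}\mathring\kappa)_i-\p_i\operatorname{tr}\mathring\kappa=T(\hat N,\p_i),
\end{equation}
where $\hat N$ is the future unit normal. Its \emph{development} is its maximal globally hyperbolic development \cite{CG}. We give the space of data sets the $C^\infty$ topology. Every neighborhood of a data set thus contains a ball of some $C^k$ norm.

\subsection{Previous results and related work}
Building on Ringstr\"om's work on scalar fields \cite{Ri1}, Rodnianski and Speck \cite{RS} and Speck \cite{S} proved the future stability of \eqref{E:FLRW} for $0<K<1/3$. L\"ubbe and Valiente Kroon \cite{LV} treated $K=1/3$. Oliynyk \cite{O1} gave a unified proof for $0<K\le1/3$. At the other end, Fournodavlos \cite{F} showed that irrotational perturbations of the stiff fluid $K=1$ can cease to be timelike in finite time.

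For $1/3<K<1$, most rigorous results concern \emph{tilted} homogeneous solutions, whose spatial velocity vanishes nowhere. Their stability was proved on a fixed background by Oliynyk \cite{O2} and by Marshall and Oliynyk \cite{MO}. Fournodavlos, Marshall and Oliynyk proved it for the coupled system, for one fluid with $K<3/7$ \cite{FMO1} and for two fluids with $K<5/7$ \cite{FMO2}. These results exclude the points at which the Rendall instability takes place.

The closest earlier work is Oliynyk's \cite{O3}. He considered plane-symmetric fluids near the non-tilted state on a fixed de Sitter background. He proved global existence for $1/3<K<1/2$, and blow-up of the density contrast for open sets of data when $1/3<K<4/9$. He identified the removal of symmetry and the coupling to gravity as the remaining steps toward Rendall's conjecture. For the coupled system, the evidence has been numerical: see Beyer, Marshall and Oliynyk \cite{BMO} in Gowdy symmetry and Marshall \cite{M} in $U(1)$ symmetry. Our estimate \eqref{E:lower} also gives a form of the norm inflation suggested in \cite{O3} and observed in \cite{M}.

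\subsection{Methodology and a model problem}
Set $H=1$, $\tau\approx e^{-t}$, $\eta=-\tau$ and $\lambda=3K-1$. If spatial derivatives are neglected, the Euler equations conserve a particle density $D$ and a momentum per particle $V$. The three-velocity $v$ and the Lorentz factor $\gamma$ are then determined by
\[
\gamma^{1-K}v=\tau^{-\lambda}D^{-K}V.
\]
Near a simple zero of $V$, the velocity passes from rest to almost the speed of light across a layer of width $h=\tau^\lambda$. Consider the model problem
\[
\p_\eta V+v(V/h)\cdot\p_xV=0.
\]
Along characteristics, $|\p_xV|$ grows at a rate of at most $Ch^{-1}|\p_xV|^2$. The coefficient $h^{-1}$ is integrable up to $\tau=0$ exactly when $K<2/3$. Equivalently, the layer is wider than the distance $\tau$ that signals can still travel.

The true system loses a derivative along characteristics, so we also need energy estimates. We use three ingredients.

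\textbf{i)} We assign to \emph{every} spatial derivative the cost $h^{-1}$. This is the true rate in a spike.

\textbf{ii)} We treat $\log\gamma$ as an unknown in addition to $v$. The resulting $5\times5$ symmetrizable form of the Euler equations is uniformly regular from $v=0$ to $|v|=1$, apart from one explicit weight $\gamma$ on the derivatives of $v$. It covers the center of a spike, its exterior and the transition between them.

\textbf{iii)} We let the weighted energies grow like $\tau^{-c}$, where $c$ is large but \emph{independent of the number of derivatives}. If we commute enough times, interpolation makes the loss at middle order arbitrarily small. At low and middle order, we then integrate the equations for $D$, $V$ and the metric as ODEs.

Several tools come from elsewhere. The conformal wave gauge and the metric variables are adapted from \cite{O1}. The variables $D$ and $\gamma^{1-K}v$ appear in \cite{O3}. Growing top-order norms are combined with low-order ODE estimates in \cite{O2,FMO1,FMO2}. The interpolation scheme in \textbf{iii)} comes from work on big bang formation; see \cite{FRS}.

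\subsection{Plan of the paper}
Sects.~\ref{S:notation}--\ref{S:norms} contain the notation, the equations and the norms. Sects.~\ref{S:diff}--\ref{S:comparison} contain the estimates, and Sect.~\ref{S:global} the proof of global existence. In Sect.~\ref{S:Rendall}, we derive the asymptotics and prove the main theorem. Sect.~\ref{S:threshold} concerns $K\geq2/3$. The equations are derived in Appendix~\ref{A:derivation}.

\section{Notation}\label{S:notation}

By scaling, we assume that $\Lambda=3$. Except in Sect.~\ref{S:threshold}, we fix $K\in(1/3,2/3)$. We set
\begin{equation}\label{E:exponents}
\lambda=3K-1,\qquad \sigma=\frac{\lambda}{1-K},\qquad \delta=\frac{1-\lambda}{2}.
\end{equation}
Then $0<\lambda<1$ and $\sigma-\lambda=\lambda K/(1-K)<2$.

Greek indices run from $0$ to $3$ and Latin indices from $1$ to $3$. Capital Latin indices refer to a frame. The time coordinate is $x^0=\eta\in[-\tau_0,0)$, where $\tau_0\le1$. We write
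\[
\tau=-\eta,\qquad h=\tau^\lambda\geq\tau,
\]
and we label time slices by $\tau$. The future is $\tau\downarrow0$.

We allow solutions to depend smoothly on a parameter $\omega\in\T^6$. This is used only to prove the density statement in Theorem~\ref{T:main}. The symbols $\pa$ and $\p^k$ denote a derivative, and the array of all derivatives of order $k$, with respect to $(x^1,x^2,x^3,\omega)$. \emph{They never include time derivatives.} The norm $\|\cdot\|_\infty$ is the supremum over $(x,\omega)$ of the Euclidean norm. Integrals and $L^2$ norms are taken over $\T^3$ at fixed $\omega$.

Two numbers $M$ and $N$ are introduced in Sect.~\ref{S:diff}. The constants $C$, and those implicit in $\lesssim$, $\approx$ and $O(\cdot)$, may depend on $K$, $M$ and $N$, but not on $\tau_0$ or $\epsilon$. \emph{The constants $c$ and $c_0$ depend only on $K$.}

\section{The Euler-Einstein system}\label{S:system}

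\subsection{The metric variables}
We write $\tilde g=\tau^{-2}g$ and set
\[
X^\mu=\eta^{-1}(g^{0\mu}+\delta_0^\mu),\qquad q^{ij}=-g^{00}g^{ij}.
\]
On the Christoffel symbols of $g$ we impose the gauge condition
\begin{equation}\label{E:gauge}
\Gamma^\mu:=g^{\alpha\beta}\Gamma^\mu_{\alpha\beta}=-2X^\mu.
\end{equation}
For each of the ten functions $\psi\in\{\eta X^\mu,q^{ij}\}$, we define
\[
Z=\begin{cases}X^\mu/2&\text{if }\psi=\eta X^\mu,\\0&\text{if }\psi=q^{ij},\end{cases}
\qquad P=\p_\eta\psi-3Z,\qquad\Psi_i=\p_i\psi.
\]
Let $Y$ be the array of all the $(\psi,Z,P,\Psi_i)$. We work in the region where $g^{00}<0$ and $(q^{ij})$ is positive definite. There $g$ is Lorentzian and the time slices are spacelike. Moreover, $g$, its first spacetime derivatives and $X$ are smooth functions of $Y$.

\subsection{The fluid variables}
Let $\ell=(-g^{00})^{-1/2}$, and let $e_0=-\ell g^{0\mu}\p_\mu$ be the future $g$-unit normal to the slices. Let $e_I=e_I^i\p_i$, where $(e^i_I)$ is the positive square root of $(g_{ij})^{-1}$. We write
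\[
u=\tau^{-1}\tilde u=\gamma L,\qquad L=e_0+v^Ie_I=\ell^{-1}(\p_\eta+w^i\p_i),\qquad\gamma=(1-|v|^2)^{-1/2}.
\]
For the energy estimates we use $U=(\theta,\zeta,v)\in\R^5$, where
\[
\theta=\frac{K}{1+K}\log\rho-\log\tau,\qquad\zeta=\log\gamma.
\]
For the ODE estimates we use
\[
D=\tau^{-3}\rho^{1/(1+K)}\gamma,\qquad V_i=\rho^{K/(1+K)}\tilde g(\tilde u,\p_i)=e^{\theta+\zeta}g(L,\p_i).
\]
The definitions imply that
\begin{gather}
\rho=(\tau^3D/\gamma)^{1+K},\qquad e^\theta=hD^K\gamma^{-K},\qquad e^{2(\theta+\zeta)}=e^{2\theta}+\sum_I(e_I^iV_i)^2,\label{E:relations}\\
\gamma^{1-K}v^I=z^I:=h^{-1}D^{-K}e_I^iV_i.\label{E:z}
\end{gather}

\subsection{Decomposition of the modified equations}
The letter $G$ denotes an array-valued function of $Y$ or $(Y,v)$ that is independent of $\tau$ and smooth for $g^{00}<0$, $(q^{ij})>0$ and $|v|\le1$. It may change at each occurrence. Note that $|v|=1$ is included. For example, $w^i=G(Y,v)$.

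\begin{proposition}[\textbf{Decomposition of the modified equations}]\label{P:decomp}
A solution to \eqref{E:EE} in the gauge \eqref{E:gauge} has the following properties.

\noindent\textbf{a)} The metric variables satisfy
\begin{equation}\label{E:Y}
\p_\eta Y+A^i(\psi)\p_iY+\tau^{-1}\cB Y=G(Y)+\tau^2De^{\theta+\zeta}G(Y,v).
\end{equation}
The matrix $\cB$ is constant, symmetric and non-negative. There is a smooth positive definite matrix $\cS_g(\psi)$ that commutes with $\cB$ and makes each $\cS_gA^i$ symmetric.

\noindent\textbf{b)} The array $U$ satisfies
\begin{equation}\label{E:U}
\p_\eta U+\cA^i(Y,v)\p_iU=\tau^{-1}f(v)+G(Y,v),\qquad f(v)=\frac{\lambda\big(-1,\,|v|^2,\,(1-|v|^2)v\big)}{1-K|v|^2}.
\end{equation}
The $\cA^i$ are of type $G(Y,v)$, and the last three rows of $\cA^i\p_iU$ have the form
\begin{equation}\label{E:rows}
w^i\p_iv+e^{-2\zeta}G^i(Y,v)\p_iU.
\end{equation}
Let $J=\operatorname{diag}(1,1,\gamma,\gamma,\gamma)$ and
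\begin{equation}\label{E:sym}
\cS=J\hat\cS J,\qquad
\hat\cS=\begin{pmatrix}1/K&|v|^2&v^{T}/\gamma\\|v|^2&1&0\\v/\gamma&0&I_3\end{pmatrix}.
\end{equation}
Then $c^{-1}\le\hat\cS\le c$. Moreover, $\cS\cA^i=J\hat\cA^iJ$, where $\hat\cA^i$ is symmetric and is a polynomial in $e^{-\zeta}$ with coefficients $G(Y,v)$.

\noindent\textbf{c)} The variables $D$ and $V$ satisfy
\begin{align}
\p_\eta\log D&=-w^i\p_i\log D-\ell e_I^i\p_iv^I+G(Y,v),\label{E:D}\\
\p_\eta V_i&=-w^j\p_jV_i-\ell e^{\theta-\zeta}\p_i\theta+\tfrac12\ell e^{\theta+\zeta}L^\alpha L^\beta\p_ig_{\alpha\beta}.\label{E:V}
\end{align}
The last term in \eqref{E:V} has the form $e^{\theta+\zeta}G(Y,v)$.
\end{proposition}

\begin{proof}
See Appendix~\ref{A:derivation}.
\end{proof}

\subsection{Local well-posedness and the continuation principle}
We place a data set on the slice $\tau=\tau_0$ by setting
\begin{equation}\label{E:data}
\begin{gathered}
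g_{00}=-1,\qquad g_{0i}=0,\qquad g_{ij}=\tau_0^2\mathring g_{ij},\qquad\p_\eta g_{ij}=2\tau_0(\mathring\kappa_{ij}-\mathring g_{ij}),\\
\p_\eta g_{00}=-g^{ij}\p_\eta g_{ij},\qquad\p_\eta g_{0j}=g^{ab}(\p_ag_{bj}-\tfrac12\p_jg_{ab}).
\end{gathered}
\end{equation}
Then $\tilde g$ induces $(\mathring g,\mathring\kappa)$, and $\Gamma^\mu=X^\mu=0$ initially.

We use the following standard facts about the Cauchy problem. For local existence and the propagation of wave gauges with a source $F^\mu(x,g)$, see \cite{CB,FR}, and \cite{O1} for the present gauge. For continuation for symmetrizable hyperbolic systems, see \cite[Ch.~2]{Ma}. For Cauchy stability, see \cite[Ch.~7]{HE} and the detailed treatment of the method in \cite[Ch.~15]{Ri2}.

\begin{proposition}[\textbf{Local theory}]\label{P:local}
\leavevmode
\begin{enumerate}
\item The data \eqref{E:data} launch a unique smooth local solution to \eqref{E:EE} and \eqref{E:gauge}. On compact intervals of existence, it depends continuously on the data and smoothly on parameters.
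\item Suppose that the solution exists for $\tau\in(\tau_1,\tau_0]$, where $\tau_1>0$. Suppose that $(Y,\theta,v)$ has bounded spatial gradient and stays in a compact subset of $\{g^{00}<0,\ (q^{ij})>0,\ |v|<1\}$. Then the solution extends past $\tau_1$.
\item Let $d$ and $d'$ be data sets induced on two Cauchy hypersurfaces of one development, and let $\mathcal O'$ be a neighborhood of $d'$. Then the development of every data set close enough to $d$ contains a Cauchy hypersurface with induced data in $\mathcal O'$.
\end{enumerate}
\end{proposition}

\section{Norms and energies}\label{S:norms}

\begin{definition}[\textbf{Pointwise norms}]
We set $W=(Y,\log D,h^{-1}V)$ and, for $k\ge1$,
\[
S_k=h^k\max\big\{\|\p^kY\|_\infty,\ \|\p^k\log D\|_\infty,\ h^{-1}\|\p^kV\|_\infty\big\}.
\]
For $M\geq1$, we let $\mathcal K_M$ be the compact set of values of $(Y,\log D,V)$ for which
\[
|Y|,\ |\log D|,\ |V|\le M,\qquad-g^{00}\ge M^{-1},\qquad(q^{ij})\ge M^{-1}I_3.
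\]
\end{definition}

\begin{definition}[\textbf{Energies}]
For $m\geq1$, we set
\begin{align*}
\ee_m&=h^m\big(|\p^m\theta|+|\p^m\zeta|+\gamma|\p^mv|+\tau^{-\sigma}|\p^mY|\big),\\
E_m^2&=h^{2m}\sum_{|\vec\alpha|=m}\int_{\T^3}\Big\{\langle\cS\pa U,\pa U\rangle+\tau^{-2\sigma}\langle\cS_g\pa Y,\pa Y\rangle\Big\}\,dx.
\end{align*}
\end{definition}

\begin{remark}[\textbf{The weight on the metric}]
The metric enters the equation for $v$, so its weight must dominate $\gamma$, which can be as large as $\tau^{-\sigma}$. The factor $\tau^2$ in \eqref{E:Y} pays for this, because $\tau^{2-\sigma}\le h^{-1}$.
\end{remark}

\section{Preliminary differential inequalities for the energies}\label{S:diff}

\subsection{The commuted equations}
Applying $\pa$ to \eqref{E:U} and \eqref{E:Y}, we obtain
\[
(\p_\eta+\cA^i\p_i)\pa U=R^U_{\vec\alpha},\qquad(\p_\eta+A^i\p_i+\tau^{-1}\cB)\pa Y=R^Y_{\vec\alpha},
\]
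where
\begin{align}
R^U_{\vec\alpha}&=\tau^{-1}\pa f(v)+\pa G(Y,v)-[\pa,\cA^i]\p_iU,\label{E:RU}\\
R^Y_{\vec\alpha}&=\pa G(Y)-[\pa,A^i]\p_iY+\tau^2\pa\big(De^{\theta+\zeta}G(Y,v)\big).\label{E:RY}
\end{align}

\begin{lemma}[\textbf{A first differential inequality}]\label{L:first}
Let $\mathcal D=\p_\eta\cS+\p_i(\cS\cA^i)$ and $\mathcal D_g=\p_\eta\cS_g+\p_i(\cS_gA^i)$. Then
\begin{align*}
\frac{d}{d\eta}E_m^2\le\frac{2\sigma}\tau E_m^2&+h^{2m}\sum_{|\vec\alpha|=m}\int_{\T^3}\langle\mathcal D\pa U+2\cS R^U_{\vec\alpha},\pa U\rangle\,dx\\
&+h^{2m}\tau^{-2\sigma}\sum_{|\vec\alpha|=m}\int_{\T^3}\langle\mathcal D_g\pa Y+2\cS_gR^Y_{\vec\alpha},\pa Y\rangle\,dx.
\end{align*}
\end{lemma}

\begin{proof}
Differentiate $E_m^2$, insert the commuted equations and integrate by parts. The terms containing $\p_\eta h^{2m}\le0$ and $-\tau^{-1}\cS_g\cB\le0$ can be discarded.
\end{proof}

\subsection{Bootstrap assumptions}
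Let $N\ge4$ be an integer, to be fixed in \eqref{E:N}. Let $M\ge1$ and $0<\epsilon\le M$. We do not require $\epsilon$ to be small. We assume that at $\tau=\tau_0$,
\begin{equation}\label{E:H}
(Y,\log D,V)\in\mathcal K_M,\qquad S_k\le\epsilon\quad(1\le k\le2N).
\end{equation}
Until Theorem~\ref{T:global}, we also assume that the solution exists on an interval $(\tau_1,\tau_0]$, and that on this interval
\begin{equation}\label{E:BA}
(Y,\log D,V)\in\mathcal K_{2M},\qquad S_k\le2\epsilon\quad(1\le k\le N).
\end{equation}
All functions $G$ and their derivatives are then bounded along the solution, and $E_m\approx\|\ee_m\|_{L^2}$.

\section{Error term estimates}\label{S:errors}

\subsection{Estimates for the fluid variables}

\begin{lemma}[\textbf{Recovering the velocity}]\label{L:Phi}
The relation $\gamma^{1-K}v=z$ defines a smooth map $(\zeta,v)=\Phi(z)$ on $\R^3$. For each $j\ge1$, its derivatives of order $j$ are bounded by $C_j(1+|z|)^{-j}$.
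\end{lemma}

\begin{proof}
In terms of $y=\gamma v\in\R^3$, we have $z=(1+|y|^2)^{-K/2}y$. This is a diffeomorphism of $\R^3$ because $K<1$. For $|z|\geq1$, the function $\zeta$ is bounded away from $0$, and
\[
\log|z|=(1-K)\zeta+\tfrac12\log(1-e^{-2\zeta}).
\]
In this range, the $\zeta$-derivatives of the right-hand side are bounded, and the first is at least $1-K$. Hence $\zeta$ is a function of $\log|z|$ with bounded derivatives of every positive order. The estimates follow from this and from $v=(1-e^{-2\zeta})^{1/2}z/|z|$.
\end{proof}

\begin{lemma}[\textbf{Pointwise estimates}]\label{L:pointwise}
We have
\begin{gather}
e^\theta\lesssim h,\qquad e^{\theta+\zeta}\lesssim1,\qquad\gamma\lesssim\tau^{-\sigma},\label{E:zero}\\
h^k|\p^kU|\lesssim\epsilon\quad(1\le k\le N),\qquad h^{N+1}|\p^{N+1}U|\lesssim\epsilon+S_{N+1}.\label{E:Uk}
\end{gather}
Moreover, $E_m(\tau_0)\lesssim\epsilon\tau_0^{-\sigma}$ for $1\le m\le2N$.
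\end{lemma}

\begin{proof}
The bounds \eqref{E:zero} follow in turn from \eqref{E:relations} and the identity $\gamma^{1-K}=h^{-1}D^{-K}e^{\theta+\zeta}$.

By \eqref{E:z}, $z$ is obtained by applying to $h^{-1}V$ a uniformly invertible matrix that depends smoothly on $(Y,\log D)$. Every derivative of $z$ with respect to $W$ is therefore $O(1+|z|)$. By Lemma~\ref{L:Phi} and the chain rule, all derivatives of positive order of the map $W\mapsto(\zeta,v)$ are bounded. The same holds for $\theta=\log h+K\log D-K\zeta$. Consequently,
\[
h^k|\p^kU|\lesssim\sum_{k_1+\dots+k_r=k}S_{k_1}\cdots S_{k_r}\qquad(1\le k\le2N).
\]
The remaining assertions follow from \eqref{E:BA} and \eqref{E:H}.
\end{proof}

\subsection{Counting Principle}
As in \cite{HS}, we reduce the product estimates to a counting rule. Here we count derivatives, and we record which unknowns occur.

\begin{lemma}[\textbf{Counting Principle}]\label{L:counting}
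Let $Q$ be a product of derivatives of components of $(U,Y)$, of positive orders $k_1,\dots,k_r$. Suppose that $k=\sum k_a\le2N+1$, and let $j=\max k_a$. Then
\begin{enumerate}
\item $h^k|Q|\lesssim\ee_j$;
\item $h^k\gamma|Q|\lesssim\ee_j$ if only components of $(v,Y)$ occur;
\item $h^k\tau^{-\sigma}|Q|\lesssim\ee_j$ if only components of $Y$ occur.
\end{enumerate}
\end{lemma}

\begin{proof}
Set aside one factor of order $j$. Each other factor has order $k_a\le N$, and is $O(h^{-k_a})$ by \eqref{E:BA} and \eqref{E:Uk}. The factor that was set aside appears in $\ee_j$ with at least the stated weight, since $1\le\gamma\lesssim\tau^{-\sigma}$.
\end{proof}

\subsection{Estimates for the error terms}
We will use the fact that $e^{-2\zeta}$, $e^{\theta\pm\zeta}$ and $De^{\theta+\zeta}$ are exponentials of linear functions of $(\theta,\zeta,\log\tau)$. A derivative $\pa$ of one of them is thus that same function times a sum of products of derivatives of $U$, of total order $|\vec\alpha|$.

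\begin{proposition}[\textbf{Error terms in the energy estimates}]\label{P:errors}
For $1\le|\vec\alpha|=m\le2N$, we have
\begin{gather}
|J^{-1}\mathcal DJ^{-1}|\le\frac c\tau+\frac Ch,\qquad|\mathcal D_g|\le\frac Ch,\label{E:div}\\
h^m|JR^U_{\vec\alpha}|\le\frac c\tau h^m|J\pa U|+\frac Ch\ee_m+\frac C\tau\sum_{1\le j<m}\ee_j,\label{E:RUest}\\
h^m\tau^{-\sigma}|R^Y_{\vec\alpha}|\le\frac Ch\sum_{1\le j\le m}\ee_j.\label{E:RYest}
\end{gather}
\end{proposition}

\begin{proof}
\emph{Proof of \eqref{E:div}.} A first derivative of $J$ equals $J\operatorname{diag}(0,0,1,1,1)$ times the corresponding derivative of $\zeta$. The matrix $\hat\cS$ is a polynomial in $(v,e^{-\zeta})$ whose coefficients depend only on $K$. Hence
\[
|J^{-1}\mathcal DJ^{-1}|\le c|\p_\eta U|+C|\p U|+C|\p Y|.
\]
By \eqref{E:U} and \eqref{E:Uk}, $|\p_\eta U|\le c/\tau+C/h$. This proves the first bound. The second holds because $|\p_\eta\psi|=|P+3Z|\lesssim1$ and $|\p Y|\lesssim h^{-1}$.

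\emph{Proof of \eqref{E:RUest}.} We treat the three terms in \eqref{E:RU} in order.

The term $\pa f(v)$ equals $f'(v)\pa v$ plus bounded multiples of products of derivatives of $v$. These products have total order $m$, and each of their factors has order less than $m$. We have $|Jf'(v)\pa v|\le c\gamma|\pa v|\le c|J\pa U|$. By Lemma~\ref{L:counting}(2), the products contribute to the last sum in \eqref{E:RUest}.

The same part of the lemma gives $h^m\gamma|\pa G(Y,v)|\lesssim\sum_{j\le m}\ee_j$.

The commutator consists of products of total order $m+1$ whose factors have order at most $m$. In the first two rows, $J$ carries no weight, and Lemma~\ref{L:counting}(1) applies. In the last three rows, we use \eqref{E:rows}. The terms coming from $w^i\p_iv$ involve only $(v,Y)$, so Lemma~\ref{L:counting}(2) applies. The other terms retain the factor $e^{-2\zeta}$, which absorbs the weight $\gamma$, so Lemma~\ref{L:counting}(1) applies. In all cases, the contribution is $\lesssim h^{-1}\sum_{j\le m}\ee_j$. Since $h^{-1}\le\tau^{-1}$, this proves \eqref{E:RUest}.

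\emph{Proof of \eqref{E:RYest}.} The first two terms in \eqref{E:RY} are covered by Lemma~\ref{L:counting}(3). By \eqref{E:zero} and Lemma~\ref{L:counting}(1), the third contributes at most $C\tau^{2-\sigma}\sum_{j\le m}\ee_j$. Finally, $\tau^{2-\sigma}\le h^{-1}$.
\end{proof}

\begin{proposition}[\textbf{Error terms in the ODE estimates}]\label{P:ODE}
Let
\[
F=\big(\p_\eta Y+\tau^{-1}\cB Y,\ \p_\eta\log D,\ h^{-1}\p_\eta V\big).
\]
Then
\begin{equation}\label{E:F}
|F|\lesssim h^{-1},\qquad h^k|\p^kF|\lesssim h^{-1}(\epsilon+S_{k+1})\quad(1\le k\le N).
\end{equation}
In addition, $|\p_\eta V|\lesssim\epsilon h^{-1}$.
\end{proposition}

\begin{proof}
By \eqref{E:Y}, \eqref{E:D} and \eqref{E:V}, each term of $F$ is a function $G(Y,v)$ times one of
\[
1,\qquad\p W,\qquad\p v,\qquad\tau^2De^{\theta+\zeta},\qquad(h^{-1}e^{\theta-\zeta})\p\theta,\qquad h^{-1}e^{\theta+\zeta}.
\]
Each of these is $O(h^{-1})$ by \eqref{E:BA} and Lemma~\ref{L:pointwise}. By the same estimates, each further derivative costs a factor $h^{-1}$. When $k\ge1$, every term contains a differentiated factor, which supplies $\epsilon$ or $S_{k+1}$. A factor of order $k+1$ occurs only linearly. This proves \eqref{E:F}. For the last assertion, we use $|\p_ig|\lesssim|\p Y|\lesssim\epsilon h^{-1}$ in \eqref{E:V}.
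\end{proof}

\section{Comparison of norms and energies}\label{S:comparison}

The only quantity in \eqref{E:F} that is not controlled by \eqref{E:BA} is $S_{N+1}$. It is controlled by a small power of the energies.

\begin{proposition}[\textbf{Recovering the lost derivative}]\label{P:comparison}
Let $\mathbf E=\sup_\omega\sum_{m=1}^{2N}E_m$ and $\vartheta=1/(N-2)$. Then
\[
S_{N+1}\lesssim\epsilon^{1-\vartheta}(\tau^{-3}\mathbf E)^\vartheta.
\]
\end{proposition}

\begin{proof}
We have $\log D=\zeta+(\theta-\log h)/K$ and $V=e^{\theta+\zeta}G(Y,v)$. Thus \eqref{E:zero} and Lemma~\ref{L:counting}(1) give $h^m\|\p^mW\|_{L^2}\lesssim h^{-1}\mathbf E$ for $1\le m\le2N$. The embedding $H^2(\T^3)\subset L^\infty(\T^3)$, applied at each $\omega$, yields
\[
S_{2N-2}\lesssim h^{-3}\mathbf E\le\tau^{-3}\mathbf E.
\]
Since $N+1=(1-\vartheta)N+\vartheta(2N-2)$, the Landau-Kolmogorov interpolation inequality for supremum norms gives $S_{N+1}\lesssim S_N^{1-\vartheta}S_{2N-2}^\vartheta$.
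\end{proof}

\section{Global existence and future-causal geodesic completeness}\label{S:global}

\begin{proposition}[\textbf{A priori estimates for the energies}]\label{P:energy}
There is a constant $c_0>0$, depending only on $K$, such that $\mathbf E\lesssim\epsilon\tau^{-c_0-4}$.
\end{proposition}

\begin{proof}
We insert Prop.~\ref{P:errors} into Lemma~\ref{L:first}. The top-order terms with coefficient $\tau^{-1}$ are $2\sigma\tau^{-1}E_m^2$ and the integrals of $c\tau^{-1}h^{2m}|J\pa U|^2$. Since $c^{-1}\le\hat\cS\le c$, we obtain
\[
\frac d{d\eta}E_m^2\le2\Big(\frac{c_0}\tau+\frac Ch\Big)E_m^2+\frac C\tau E_m\sum_{1\le j<m}E_j,
\]
with $c_0$ independent of $m$, $N$ and $M$. Set $\hat E_m=(\tau/\tau_0)^{c_0}E_m$. As $h^{-1}$ is integrable, Gronwall's inequality gives
\[
\hat E_m(\tau)\lesssim\epsilon\tau_0^{-\sigma}+\sum_{1\le j<m}\int_\tau^{\tau_0}\hat E_j(\tau')\frac{d\tau'}{\tau'}.
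\]
By induction on $m$,
\[
\hat E_m\lesssim\epsilon\tau_0^{-\sigma}\big(1+\log(\tau_0/\tau)\big)^{m-1}\lesssim\epsilon\tau^{-4},
\]
where we have used $\sigma<3$.
\end{proof}

Since $c_0$ does not depend on $N$, we may now fix $N=N(K)$ so that
\begin{equation}\label{E:N}
N\ge2+(c_0+7)/\delta.
\end{equation}

\begin{theorem}[\textbf{Global existence from a late slice}]\label{T:global}
For every $M\ge1$ there is a $\tau_*>0$ with the following property. Suppose that $\tau_0\le\tau_*$, $0<\epsilon\le M$, and that a data set placed at $\tau_0$ satisfies \eqref{E:H}. Then the following hold.
\begin{enumerate}
\item The solution exists for all $\tau\in(0,\tau_0]$ and satisfies \eqref{E:BA}.
\item There are $g_\infty,V_\infty\in C^1$ and a continuous function $D_\infty>0$ such that
\begin{gather}
|g-g_\infty|+|V-V_\infty|\lesssim\tau,\qquad|\log D-\log D_\infty|\lesssim\tau^{1-\lambda},\label{E:limits}\\
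\|V-V_\infty\|_{C^1}\lesssim\epsilon\tau^{1-\lambda}.\label{E:C1}
\end{gather}
\item In the orthonormal frame $(\tau e_0,\tau e_I)$, the Riemann tensor of $\tilde g$ differs from that of de Sitter space by $O(\tau)$.
\item The metric $\tilde g$ is future causally geodesically complete.
\end{enumerate}
\end{theorem}

\begin{proof}
(1) Assume \eqref{E:BA} on $(\tau_1,\tau_0]$. Props.~\ref{P:comparison} and~\ref{P:energy} and \eqref{E:N} give $S_{N+1}\lesssim\epsilon\tau^{-\delta}$. We integrate \eqref{E:F} at fixed $(x,\omega)$. The term $\tau^{-1}\cB\pa Y$ can only decrease $|\pa Y|$, and the weights $h^k$ and $h^{k-1}$ in $S_k$ are non-increasing in $\eta$. Therefore, for $1\le k\le N$,
\[
S_k(\tau)\le\epsilon+C\epsilon\int_0^{\tau_0}(\tau')^{-\lambda-\delta}\,d\tau'\le\epsilon(1+C\tau_0^\delta).
\]
In the same way, $|Y|$, $|\log D|$ and $|V|$ are at most $M+C\tau_0^{1-\lambda}$. Since $|\p_\eta\psi|\lesssim1$, the quantities $g^{00}$ and $q^{ij}$ change by $O(\tau_0)$. For small $\tau_*$, these bounds strictly improve \eqref{E:BA}. If $\tau_1>0$, then \eqref{E:relations} and Lemma~\ref{L:pointwise} verify the hypotheses of Prop.~\ref{P:local}(2). A continuity argument proves (1).

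(2) By Prop.~\ref{P:ODE} with $k\le1$,
\[
|\p_\eta V|\lesssim1,\qquad|\p_\eta\log D|\lesssim h^{-1},\qquad|\p_\eta V|+|\p_\eta\p V|\lesssim\epsilon h^{-1}.
\]
Since $\p_\eta g=G(Y)$, we also have $|\p_\eta g|\lesssim1$ and $|\p_\eta\p g|\lesssim h^{-1}$. It remains to integrate in time.

(3) By the conformal transformation law, the frame components in question are those of a space of constant curvature $-g^{00}=1+O(\tau)$, up to terms of size $\tau|\nabla^2\tau|+\tau^2|\mathrm{Riem}[g]|$. Here $\nabla$ is the connection of $g$. Its Christoffel symbols are bounded, so $|\nabla^2\tau|\lesssim1$. Moreover, $|\mathrm{Riem}[g]|\lesssim1+|\p_\eta Y|+|\p Y|\lesssim\tau^{-1}$.

(4) Consider a future-inextendible causal geodesic with $\tilde g(\dot x,\dot x)=-\mathsf m^2$, where $\mathsf m\in\{0,1\}$. Along it, $\tau\to0$. Let $\pi_\alpha=\tilde g_{\alpha\beta}\dot x^\beta$ and $\pi^0=g^{0\alpha}\pi_\alpha$. Then
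\[
\dot\eta=\tau^2\pi^0,\qquad(\ell\pi^0)^2=\frac{\mathsf m^2}{\tau^2}+\sum_I(e_I^i\pi_i)^2,\qquad\frac{d\pi_i}{d\eta}=-\frac{\p_ig^{\alpha\beta}\pi_\alpha\pi_\beta}{2\pi^0}.
\]
Hence $|d\pi_i/d\eta|\lesssim\pi^0\lesssim\tau^{-1}+\sum_j|\pi_j|$. By Gronwall's inequality, the $\pi_i$ grow at most like $\log(1/\tau)$. Thus $\dot\eta/\tau$ is bounded, and the affine length is infinite.
\end{proof}

By (4), this solution is the whole future of the slice $\tau=\tau_0$ in its development.

\section{The Rendall instability}\label{S:Rendall}

\subsection{Asymptotics of the fluid}
Let $\Upsilon(r)\ge1$ be the solution to $\Upsilon^{-K}\sqrt{\Upsilon^2-1}=r$. Then $\gamma=\Upsilon(|z|)$, $\Upsilon(0)=1$, and $\Upsilon(r)\sim r^{1/(1-K)}$ as $r\to\infty$. For a single solution as in Theorem~\ref{T:global}, we set
\[
\xi^I=D_\infty^{-K}\,e_I^i[g_\infty]\,(V_\infty)_i,\qquad\cZ=\{x\in\T^3:V_\infty(x)=0\}.
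\]
We also define an endomorphism $B$ of $\tilde u^\perp$ by $B(e)=\tilde\nabla_e\tilde u-e$. It measures the shear, the vorticity and the deviation of the fluid's expansion from the Hubble rate.

\begin{theorem}[\textbf{Asymptotics of the fluid}]\label{T:fluid}
After decreasing $\tau_*$ if necessary, the solutions of Theorem~\ref{T:global} have the following properties.
\begin{enumerate}
\item Uniformly on $\T^3$, we have $|\p\log\rho|\lesssim\epsilon\tau^{-\lambda}$ and
\begin{equation}\label{E:uniform}
(\zeta,v)=\Phi(\tau^{-\lambda}\xi)+O(\tau^{1-\lambda}),\qquad
\rho=\Big(\frac{\tau^3D_\infty}{\Upsilon(\tau^{-\lambda}|\xi|)}\Big)^{1+K}\big(1+O(\tau^{1-\lambda})\big).
\end{equation}
In particular, on $\cZ$, $v\to0$ and $\tau^{-3(1+K)}\rho$ has a positive limit. Off $\cZ$, $|v|\to1$ and $\tau^{-2(1+K)/(1-K)}\rho$ has a positive limit.
\item On each compact subset of $\T^3\setminus\cZ$, the density contrast $\p\log\rho$ stays bounded.
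\item On each ball centered at a boundary point of $\cZ$, the supremum of $|\p\log\rho|$ tends to infinity as $\tau\to0$.
\item Let $x_*\in\cZ$ and $\p V_\infty(x_*)\ne0$. Then $\xi$ has a derivative $\mathsf A\neq0$ at $x_*$, and
\begin{equation}\label{E:profile}
\lim_{\tau\to0}\frac{\rho(\tau,x_*+\tau^\lambda y)}{\rho(\tau,x_*)}=\Upsilon(|\mathsf Ay|)^{-1-K}
\end{equation}
locally uniformly in $y\in\R^3$. For every neighborhood $\mathcal N$ of $x_*$, every $k\geq1$ and every $r\in[1,\infty]$,
\begin{equation}\label{E:lower}
\liminf_{\tau\to0}\tau^{\lambda(k-3/r)}\|\p^k\log\rho\|_{L^r(\mathcal N)}>0.
\end{equation}
In particular, $\sup_{\mathcal N}|\p\log\rho|$ grows exactly like $\tau^{-\lambda}$.
\item Each point of $\T^3$ is the limit, as $\tau\to0$, of exactly one flow line of $\tilde u$. This line has infinite future length if and only if the point lies in $\cZ$. In that case, $|B|\lesssim e^{-(2-3K)s}$ along it, where $s$ is the proper time measured from $\tau_0$.
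\end{enumerate}
\end{theorem}

\begin{proof}
(1) The first bound is \eqref{E:Uk} with $k=1$. By \eqref{E:z} and \eqref{E:limits},
\[
|z-h^{-1}\xi|\lesssim\tau^{1-\lambda}(1+h^{-1}|\xi|).
\]
For small $\tau_*$, Lemma~\ref{L:Phi} gives $|\Phi'|\lesssim(1+h^{-1}|\xi|)^{-1}$ on the segment joining these two points. This proves the formula for $(\zeta,v)$. The formula for $\rho$ follows from \eqref{E:relations}. For the last assertion, note that $3+\sigma=2/(1-K)$.

(2) In this step, constants may depend on the solution and the compact set. On that set, $|V|$ is bounded below for small $\tau$. Every derivative of $z$ with respect to $\hat W=(Y,\log D,V)$ is then $O(|z|)$. By Lemma~\ref{L:Phi}, the derivatives of positive order of the map $\hat W\mapsto U$ are bounded uniformly in $\tau$. Thus \eqref{E:Y}, \eqref{E:D}, \eqref{E:V} and \eqref{E:zero} give
\begin{equation}\label{E:localODE}
\p_\eta|\p^k\hat W|\lesssim\sum_{k_1+\dots+k_r\le k+1}|\p^{k_1}\hat W|\cdots|\p^{k_r}\hat W|\qquad(1\le k<N),
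\end{equation}
where all $k_a\geq1$. We claim that, for $0\le n<N$,
\[
|\p^k\hat W|\lesssim\tau^{-(k\lambda-n\delta)_+}\qquad(1\le k\le N-n).
\]
For $n=0$, this follows from \eqref{E:BA}. If it holds for $n$, then for $k\le N-n-1$ the right-hand side of \eqref{E:localODE} is
\[
\lesssim\tau^{-((k+1)\lambda-n\delta)_+}\le\tau^{-\lambda-\delta}\,\tau^{-(k\lambda-(n+1)\delta)_+}.
\]
Since $\lambda+\delta<1$, integration proves the claim for $n+1$. By \eqref{E:N}, $(N-1)\delta>\lambda$. Taking $n=N-1$, we find that $\p\hat W$ is bounded, and hence so is $\p\theta$.

(3) The center $x_*$ lies in $\cZ$, and the ball contains a point $x\notin\cZ$. By (1), $\log\rho(\tau,x_*)-\log\rho(\tau,x)\to\infty$. Now apply the mean value theorem.

(4) The vector $\xi$ is a continuous invertible matrix applied to $V_\infty$, which is $C^1$ and vanishes at $x_*$. Hence $h^{-1}\xi(x_*+hy)\to\mathsf Ay$ locally uniformly, with $\mathsf A\ne0$. Then \eqref{E:uniform} gives \eqref{E:profile}.

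The function $\log\Upsilon(|\mathsf Ay|)$ is unbounded and grows logarithmically, so it is not a polynomial. For each $k$, one of its derivatives of order $k$ therefore has a non-zero pairing with a test function. Taking logarithms in \eqref{E:profile} and using H\"older's inequality, we obtain a positive lower bound for the $L^r$ norm of $\p_y^k\log\rho(\tau,x_*+hy)$ on a fixed ball, for small $\tau$. Rescaling gives \eqref{E:lower}.

(5) The flow lines solve $dx/d\eta=w$, where $|w|\lesssim1$ and $|\p w|\lesssim h^{-1}$. Since $h^{-1}$ is integrable, this ODE is uniquely solvable up to and from $\eta=0$. Proper time satisfies $ds=\ell\,d\eta/(\tau\gamma)$. If the endpoint is not in $\cZ$, then $\gamma$ grows like $\tau^{-\sigma}$, and the length is finite.

If the endpoint is in $\cZ$, then $V=O(\tau)$ along the line by \eqref{E:limits}. Hence $v=O(\tau^{1-\lambda})$ and $\gamma/\ell=1+O(\tau^{1-\lambda})$, so that $s=\log(\tau_0/\tau)+O(1)$. For $e\perp u$, the conformal change of connection gives $\tilde\nabla_e\tilde u=\tau\nabla_eu+(\gamma/\ell)e$. By \eqref{E:Uk}, $|B|\lesssim\tau^{1-\lambda}=\tau^{2-3K}$.
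\end{proof}

\subsection{Perturbations that satisfy the constraints}\label{SS:constraints}
Let $d_{\tau_0}$ be the data set of \eqref{E:FLRW} on the slice $a=1/\tau_0$. When it is placed at $\tau_0$ by \eqref{E:data}, it gives
\[
g_{ij}=\delta_{ij},\qquad\p_\eta g_{ij}=\frac{2}{\tau_0}\Big(\sqrt{1+\bar\rho\tau_0^{3+3K}/3}-1\Big)\delta_{ij},\qquad D=\bar D:=\bar\rho^{1/(1+K)},\qquad V=0.
\]
We fix $M\geq2$, depending only on $\bar\rho$ and $K$, so that these values lie in $\mathcal K_{M/2}$ for all $\tau_0\le1$. We then consider $\tau_0\le\tau_*$. Theorem~\ref{T:global} applies, with $\epsilon=1$, to all data sets $d$ near $d_{\tau_0}$. The map $d\mapsto V_\infty[d]\in C^1(\T^3)$ is continuous, by Prop.~\ref{P:local}(1) and the uniformity of \eqref{E:C1}.

The matter terms in \eqref{E:constraints} are
\begin{equation}\label{E:matter}
T(\hat N,\hat N)=\rho\big((1+K)\gamma^2-K\big),\qquad T(\hat N,\p_i)=-(1+K)\tau_0^3DV_i.
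\end{equation}
As a function of $(\rho,V)$, this is a local diffeomorphism near any point with $\rho>0$ and $V=0$. Thus every pair $(\mathring g,\mathring\kappa)$ close to that of $d_{\tau_0}$ extends uniquely to a data set close to $d_{\tau_0}$, by solving \eqref{E:constraints} pointwise for the fluid.

Let $\chi$ be a smooth one-form whose components have mean zero. Using Fourier series, we solve $\Delta b_i+\frac13\p_i\p_jb_j=-(1+K)\bar D\chi_i$ with $b$ of mean zero, and we set
\[
\Sigma_{ij}[\chi]=\p_ib_j+\p_jb_i-\tfrac23\delta_{ij}\p_ab_a.
\]
Then $\Sigma_{ii}=0$ and $\p_j\Sigma_{ij}=-(1+K)\bar D\chi_i$. For $d$ near $d_{\tau_0}$ and small $\chi$, let $d\oplus\chi$ be the data set obtained by replacing $\mathring\kappa$ with $\mathring\kappa+\tau_0\Sigma[\chi]$ and solving for the fluid.

\begin{lemma}[\textbf{Prescribing $V_\infty$ approximately}]\label{L:prescribe}
Let $\chi(x,\omega)$ be a smooth family of such one-forms. There is a constant $C_\chi$, independent of $\tau_0$, such that
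\[
\big\|\varepsilon^{-1}V_\infty[d\oplus\varepsilon\chi]-\chi\big\|_{C^1(\T^3\times\T^6)}\le C_\chi\tau_0^{1-\lambda}.
\]
This holds for all $\varepsilon>0$ below a threshold depending on $\tau_0$, and all $d$ in a neighborhood of $d_{\tau_0}$ depending on $\varepsilon$.
\end{lemma}

\begin{proof}
First take $d=d_{\tau_0}$, and differentiate in $\varepsilon$ at $\varepsilon=0$. Since $\mathring\kappa$ is pure trace and $\Sigma$ is trace-free, the left-hand side of the first constraint has zero variation. Hence $\rho$ and $D$ have zero variation. The left-hand side of the second constraint has variation $\tau_0^3\p_j\Sigma_{ij}$, so the variation of $V$ is $\chi$ by \eqref{E:matter}. By \eqref{E:data}, the only metric quantity that varies is $\p_\eta g_{ij}$, and its variation is $2\tau_0^2\Sigma_{ij}$.

For fixed $\tau_0$, the Taylor remainder is of order $\varepsilon^2$ in $C^{2N}$. So for small $\varepsilon$, and then for $d$ close enough to $d_{\tau_0}$, the family $d\oplus\varepsilon\chi$ satisfies \eqref{E:H} with $\epsilon=C'_\chi\varepsilon$, where $C'_\chi$ is independent of $\tau_0$. It also satisfies $\|V(\tau_0)-\varepsilon\chi\|_{C^1}\le\varepsilon\tau_0$. The lemma follows from \eqref{E:C1} at $\tau=\tau_0$.
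\end{proof}

\subsection{Statement and proof of the main theorem}
We call a zero of $V_\infty$ \emph{non-degenerate} if the matrix $(\p_j(V_\infty)_i)$ is invertible there.

\begin{theorem}[\textbf{Global existence and the Rendall instability}]\label{T:main}
Let $\Lambda>0$, $\bar\rho>0$ and $1/3<K<2/3$. There is an open set $\mathcal U$ of data sets, containing the data of \eqref{E:FLRW} on every slice of constant $t$, with the following properties.
\begin{enumerate}
\item The development of each element of $\mathcal U$ is future causally geodesically complete. In units with $\Lambda=3$, the future of one of its Cauchy hypersurfaces has coordinates in which all conclusions of Theorems~\ref{T:global} and~\ref{T:fluid} hold.
\item For an open and dense subset of $\mathcal U$, these coordinates can be chosen so that all zeros of $V_\infty$ are non-degenerate. Then $\cZ$ is finite, and the density contrast is locally bounded off $\cZ$. At each point of $\cZ$, it blows up like $\tau^{-(3K-1)}$, and the density has the profile \eqref{E:profile}.
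\item This subset contains two disjoint open sets, each of which has the FLRW data in its closure. On the first, $\cZ$ has exactly eight points. On the second, $\cZ$ is empty.
\end{enumerate}
\end{theorem}

\begin{proof}
Consider the one-forms
\begin{gather*}
\chi^{(1)}=\sum_{i=1}^3\sin x^i\,dx^i,\qquad\chi^{(2)}=\cos x^3\,dx^1+\sin x^3\,dx^2,\\
\chi^{(3)}=\sum_{i=1}^3(\sin\omega_i\cos x^i+\sin\omega_{i+3}\sin x^i)\,dx^i.
\end{gather*}
The first has exactly eight zeros, all non-degenerate. The second has none. For the third, the map $\p_\omega\chi^{(3)}:\R^6\to\R^3$ is onto at every point of $\T^3\times[-1,1]^6$. All three properties persist under $C^1$-small perturbations. We fix $\tau_0$ so small that they persist under the errors in Lemma~\ref{L:prescribe}. Next we fix an admissible $\varepsilon_0$ for $\chi^{(3)}$. Finally, we fix an open neighborhood $\mathcal U_0$ of $d_{\tau_0}$ on which Theorem~\ref{T:global} applies, and on which the lemma applies to $\varepsilon_0\chi^{(3)}$.

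\emph{Step 1: data on the late slice.} Let $\mathcal G_0\subset\mathcal U_0$ be the set of data for which all zeros of $V_\infty$ are non-degenerate. By the continuity of $d\mapsto V_\infty[d]$, it is open, and the number of zeros is locally constant on it. For all small $\varepsilon>0$, the data sets $d_{\tau_0}\oplus\varepsilon\chi^{(1)}$ and $d_{\tau_0}\oplus\varepsilon\chi^{(2)}$ lie in $\mathcal G_0$. They have eight zeros and no zeros, respectively.

To prove that $\mathcal G_0$ is dense, let $d\in\mathcal U_0$. The map
\[
\T^3\times(-1,1)^6\ni(x,\omega)\longmapsto V_\infty\big[d\oplus\varepsilon_0\chi^{(3)}(\cdot,\omega)\big](x)\in\R^3
\]
is a $C^1$ submersion. Its zero set is therefore empty or a six-dimensional $C^1$ manifold. The projection of this manifold to $\omega$ is a $C^1$ map between manifolds of equal dimension, so almost every $\omega$ is a regular value by Sard's theorem. The regular values are exactly those for which all zeros in $x$ are non-degenerate. Since $d\oplus\varepsilon_0\chi^{(3)}(\cdot,\omega)\to d$ as $\omega\to0$, density follows.

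\emph{Step 2: data on other slices.} For an open set $\mathcal O\subset\mathcal U_0$, let $\mathcal O^\sharp$ consist of the data sets whose development contains a Cauchy hypersurface with induced data in $\mathcal O$. By Prop.~\ref{P:local}(3), $\mathcal O^\sharp$ is open. Suppose that the development of $d$ contains a Cauchy hypersurface with data $d'$ in the closure of $\mathcal O$. The same proposition, with $d$ and $d'$ interchanged, shows that $d$ lies in the closure of $\mathcal O^\sharp$.

We set $\mathcal U=\mathcal U_0^\sharp$. Then (1) follows from Theorems~\ref{T:global} and~\ref{T:fluid}. For (2), we take $\mathcal G_0^\sharp$. For (3), we apply the same operation to the subsets of $\mathcal G_0$ with eight zeros and with none. The resulting sets are disjoint: by Theorem~\ref{T:fluid}(5), the number of zeros is the number of future-complete flow lines, which does not depend on coordinates.
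\end{proof}

\section{The threshold $K=2/3$}\label{S:threshold}

The next result shows that Theorem~\ref{T:main}(1) is false for $2/3\le K<1$. Its mechanism is the classical growth of vorticity in such fluids; see, for example, \cite{BH}.

\begin{proposition}[\textbf{Sharpness}]
Let $2/3\le K<1$. There are data sets arbitrarily close to the FLRW data whose development either is future timelike geodesically incomplete, or contains a future-complete flow line with $\int^\infty|B|\,ds=\infty$.
\end{proposition}

\begin{proof}
The construction of $d\oplus\chi$ is valid for these $K$. The data set $d_{\tau_0}\oplus\varepsilon\sin x^1\,dx^2$ is invariant under $x\mapsto-x$, and this symmetry extends to its development. It fixes the flow line through $x=0$ and acts as $-1$ on $\tilde u^\perp$ there. The line is therefore a geodesic. Suppose that it is future-complete.

The two-form $\varpi=d(\rho^{K/(1+K)}\tilde u_\mu dx^\mu)$ satisfies $\iota_{\tilde u}\varpi=0$, and hence $\mathcal L_{\tilde u}\varpi=0$. At the initial point, $\varpi(\p_1,\p_2)=\varepsilon+o(\varepsilon)\ne0$. With $|B|$ the operator norm, we have along the line
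\[
\frac d{ds}\log|\varpi|\ge-2-2|B|,\qquad\frac d{ds}\log\rho^{K/(1+K)}=-K(3+\operatorname{tr}B).
\]
Thus $\frac d{ds}\log(\rho^{-K/(1+K)}|\varpi|)\ge3K-2-5|B|\geq-5|B|$. The form $\rho^{-K/(1+K)}\varpi$ is twice the antisymmetric part of $B$. If $|B|$ were integrable, it would therefore be bounded below by a positive constant, which is a contradiction.
\end{proof}

This loss of decay need not produce shocks. We illustrate the point in the setting of \cite{O3}, where global existence turns out to hold for all $1/3<K<1$. Let $g$ be the Minkowski metric. Consider the Euler equations alone, for flows that depend only on $(\eta,x^1)$ and have $u=\cosh\beta\,\p_\eta+\sinh\beta\,\p_1$. Write $v=\tanh\beta$, $c_s=\sqrt K$ and
\[
q_\pm=-\tau\p_1(\beta\pm\theta/c_s),\qquad Q_\pm(\beta)=\frac{1\mp(2K-1)v/c_s}{1-v^2}>0.
\]

\begin{proposition}[\textbf{No shocks in plane symmetry on de Sitter space}]
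Let $1/3<K<1$. Smooth periodic data with $-\sigma\le q_\pm\le Q_\pm(\beta)$ launch solutions that are smooth for all $\tau\in(0,\tau_0]$. This includes all $C^1$-small plane-symmetric perturbations of the fluid at rest.
\end{proposition}

\begin{proof}
Set
\[
c_\pm=\frac{v\pm c_s}{1\pm c_sv},\qquad L_\pm=\tau(\p_\eta+c_\pm\p_1),\qquad r_\pm=\beta\pm\frac{\theta-\lambda\log\tau}{c_s}.
\]
The Euler equations \eqref{A:Euler} become $L_\pm r_\pm=\sigma(c_\pm\mp c_s)$. Thus $\beta$ and $\theta$ are bounded as long as $\tau$ is bounded away from $0$, and it suffices to propagate the bounds on $q_\pm$. With primes denoting $\beta$-derivatives, we have
\[
L_\pm q_\pm=-q_\pm+\tfrac12c_\pm'(q_++q_-)(q_\pm+\sigma),\qquad L_\pm\beta=\frac{\lambda v\mp c_s(1-v^2)q_\mp}{1-Kv^2}.
\]
The lower bound persists because $L_\pm q_\pm=\sigma>0$ when $q_\pm=-\sigma$.

The formulas $v=-x^1/\tau$ and $\theta=(K-\frac12)\log(\tau^2-(x^1)^2)$ define an exact solution on $|x^1|<\tau$. It takes all values of $\beta$ and has $q_\pm=Q_\pm(\beta)$. Hence the expression for $L_\pm(q_\pm-Q_\pm)$ in terms of $(\beta,q_+,q_-)$ vanishes when $(q_+,q_-)=(Q_+,Q_-)$. Expanding about this point, we find that
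\[
L_\pm(q_\pm-Q_\pm)=a_\pm(q_\pm-Q_\pm)+b_\pm(q_\mp-Q_\mp),
\]
where $a_\pm$ is continuous and
\[
b_\pm=\tfrac12c_\pm'(Q_\pm+\sigma)\pm\frac{c_s(1-v^2)}{1-Kv^2}Q_\pm'=\frac{(1-K)(2c_s\pm v)}{2c_s(1\mp c_sv)}.
\]
Since $2c_s>1$, we have $b_\pm>0$. Integrating this linear system along the characteristics shows that the inequalities $q_\pm\le Q_\pm$ persist.
\end{proof}

\appendix

\section{Derivation of the Modified System}\label{A:derivation}

We prove Prop.~\ref{P:decomp}. Indices are raised with $g$, and $\hat\square=g^{\alpha\beta}\p_\alpha\p_\beta$.

\subsection*{The metric equations}
By the conformal transformation law of the Ricci tensor, the Einstein equations for $\tilde g=\eta^{-2}g$ read
\begin{multline}\label{A:Einstein}
\mathrm{Ric}^{\mu\nu}-\frac2\eta g^{\mu\alpha}g^{\nu\beta}\Gamma^0_{\alpha\beta}-\frac1\eta(\Gamma^0+3X^0)g^{\mu\nu}\\
=\tau^2De^{\theta+\zeta}\Big((1+K)L^\mu L^\nu+\frac{1-K}2(1-|v|^2)g^{\mu\nu}\Big).
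\end{multline}
Here we have used $\rho\gamma^2=\tau^4De^{\theta+\zeta}$. We write $\simeq$ for equality modulo terms of the form of the right-hand side of \eqref{E:Y}. We have
\begin{align*}
\mathrm{Ric}^{\mu\nu}&\simeq\tfrac12\hat\square g^{\mu\nu}+g^{\alpha(\mu}\p_\alpha\Gamma^{\nu)},\\
g^{\alpha(\mu}\p_\alpha\Gamma^{\nu)}&=-\frac2\eta g^{\alpha(\mu}\p_\alpha g^{\nu)0}+\frac2\eta g^{0(\mu}X^{\nu)},\\
g^{\mu\alpha}g^{\nu\beta}\Gamma^0_{\alpha\beta}&=-g^{\alpha(\mu}\p_\alpha g^{\nu)0}+\tfrac12g^{0\alpha}\p_\alpha g^{\mu\nu},
\end{align*}
where the second line uses \eqref{E:gauge}. We insert these identities and $g^{0\mu}=-\delta_0^\mu+\eta X^\mu$ into \eqref{A:Einstein}, and obtain
\[
\hat\square g^{\mu\nu}+\frac2\eta\big(\p_\eta g^{\mu\nu}-\delta_0^\mu X^\nu-\delta_0^\nu X^\mu-X^0g^{\mu\nu}\big)\simeq0.
\]
In particular,
\[
\Big(\hat\square+\frac2\eta\p_\eta\Big)g^{0\nu}\simeq\frac2\eta X^\nu,\qquad\Big(\hat\square+\frac2\eta\p_\eta\Big)g^{ij}\simeq\frac2\eta X^0g^{ij}.
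\]
In the equation for $q^{ij}=-g^{00}g^{ij}$, the two singular sources combine to $-2(X^0)^2g^{ij}\simeq0$. Thus each $\psi$ satisfies $\hat\square\psi+2\eta^{-1}(P+Z)\simeq0$. Multiplying by $\ell^2=1+\eta\ell^2X^0$, we get
\[
\p_\eta^2\psi-2\ell^2g^{0i}\p_i\p_\eta\psi-\ell^2g^{ij}\p_i\Psi_j+\frac2\tau(P+Z)\simeq0.
\]
For $\psi=\eta X^\mu$, we have $\p_iZ=\Psi_i/(2\eta)$, and so $g^{0i}\p_iZ=\frac12X^i\Psi_i\simeq0$. Hence
\begin{gather*}
\p_\eta P-2\ell^2g^{0i}\p_iP-\ell^2g^{ij}\p_i\Psi_j+\frac{P+Z}{2\tau}\simeq0,\\
\p_\eta Z+\frac{P+Z}{2\tau}=0,\qquad\p_\eta\Psi_i-\p_iP+\frac{3\Psi_i}{2\tau}=0.
\end{gather*}
For $\psi=q^{ij}$, we have $Z=0$ and
\[
\p_\eta P-2\ell^2g^{0i}\p_iP-\ell^2g^{ij}\p_i\Psi_j+\frac{2P}\tau\simeq0,\qquad\p_\eta\Psi_i-\p_iP=0.
\]
Together with $\p_\eta\psi=P+3Z$, these equations form \eqref{E:Y}. The quadratic form of $\cB$ is $\frac12(P+Z)^2+\frac32|\Psi|^2$ on the blocks of the first kind, and $2P^2$ on those of the second kind. On every block, we take the quadratic form of $\cS_g$ to be $\psi^2+Z^2+P^2+\ell^2g^{ij}\Psi_i\Psi_j$. This proves part \textbf{a)}.

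\subsection*{The fluid equations}
The Euler equations state that $\rho^{1/(1+K)}\tilde u$ is divergence-free and that $\iota_{\tilde u}d(\rho^{K/(1+K)}\tilde u_\mu dx^\mu)=0$. In terms of $g$, they are
\begin{equation}\label{A:Euler}
\nabla_\alpha(DL^\alpha)=0,\qquad\iota_ud(e^\theta u_\mu dx^\mu)=0.
\end{equation}
The connection coefficients of the frame $(e_0,e_I)$ are of type $G(Y)$. The first equation therefore gives \eqref{E:D}. With $V_\alpha=e^\theta u_\alpha$, the second equation and the relation $g^{\alpha\beta}V_\alpha V_\beta=-e^{2\theta}$ give
\[
u^\alpha\p_\alpha V_i=u^\alpha\p_iV_\alpha=-e^\theta\p_i\theta+\tfrac12e^\theta u^\alpha u^\beta\p_ig_{\alpha\beta}.
\]
Multiplying by $\ell/\gamma$, we obtain \eqref{E:V}. This proves part \textbf{c)}.

The second equation in \eqref{A:Euler} can also be written as
\[
\nabla_LL+(L\theta+L\zeta)L+\gamma^{-2}\nabla\theta=0.
\]
We take its $e_0$ component, and its $e_I$ component minus $v^I$ times its $e_0$ component. In the first equation of \eqref{A:Euler}, we substitute $\log D=\zeta+(\theta-\lambda\log\tau)/K$ and add the identity $v^Ie_0v^I-\gamma^{-2}e_0\zeta=0$. The result is
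\begin{align*}
K^{-1}L\theta+(L-\gamma^{-2}e_0)\zeta+(e_I+v^Ie_0)v^I&=-\frac\lambda{K\ell\tau}+G(Y,v),\\
(L-\gamma^{-2}e_0)\theta+L\zeta&=G(Y,v),\\
\gamma^{-2}(e_I+v^Ie_0)\theta+Lv^I&=G(Y,v).
\end{align*}
Since $\gamma^{-2}=1-|v|^2$, the matrix multiplying $e_0U$ is a polynomial in $v$. Its determinant is
\[
K^{-1}-|v|^4-\gamma^{-2}|v|^2=K^{-1}-|v|^2\ge K^{-1}-1>0.
\]
Multiplying by $\ell$ and solving for $\p_\eta U$ gives \eqref{E:U}. Substituting the resulting expression for $\p_\eta\theta$ into the third equation gives \eqref{E:rows}.

If we instead multiply the system by $\ell J^2$, it becomes symmetric. The coefficient of $\p_\eta U$ is then the matrix $\cS$ of \eqref{E:sym}, and the coefficient of $\p_iU$ has the stated form $J\hat\cA^iJ$. Finally, $\hat\cS$ is bounded, its lower right $4\times4$ block is the identity, and the Schur complement of that block is $K^{-1}-|v|^2$. Hence $c^{-1}\le\hat\cS\le c$. This proves part \textbf{b)}. \qed

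\end{document}
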